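# The torsion Adams spectral sequence and an algebraic model for rational $G$-spectra, for every compact Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a torus of rank $r$, Greenlees constructed an Adams spectral sequence for rational equivariant spectra from the Borel homology of geometric fixed points. He showed that the injective dimension of the underlying abelian category lies between $r+1$ and $2r$. We construct the category and the spectral sequence for every compact Lie group of rank $r\ge1$. We prove that the injective dimension is exactly $r+1$, and that differential objects in the category model all rational $G$-spectra.

## 1. Introduction

Let $G$ be a compact Lie group of rank $r\geq1$, not necessarily connected. Subgroups are closed, homology is rational, and $\mathcal T$ is the stable ∞-category of rational genuine $G$-spectra. For a subgroup $K$, let $W_K=N_G(K)/K$, with identity component $W_K^e$. Put
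$$\phi_K(X)=H_*(\Phi^KX),\qquad h_K(X)=H_*\big((\Phi^KX)_{hW_K^e}\big).$$
Then $h_K(X)$ lies in the category $\mathrm{Tors}_K$ of graded torsion modules over the twisted group ring $H^*(BW^e_K)[\pi_0W_K]$.

### Previous results

For $G$ a torus, Greenlees [G4] assembles the $h_K(X)$ into an object of an abelian category, the *torsion model*. His main theorem [G4, Theorem 9.1] is a finite Adams spectral sequence based on this category. He bounds its injective dimension between $r+1$ and $2r$, and leaves the exact value open for $r\geq2$ [G4, Proposition 7.2 and §7.3]. He also proposes promoting the torsion model to a model of $\mathcal T$.

Balchin, Greenlees, Pol and Williamson obtain such a model for the circle [BGPW1]. For finite-dimensional Noetherian Balmer spectra, which covers tori, they give a homotopical torsion model made of diagrams of module spectra [BGPW2].

More generally, Greenlees conjectured that for every $G$, rational $G$-spectra are modelled by differential objects in a graded abelian category [G1]. For tori this holds with the *standard model*, which has injective dimension $r$ and its own Adams spectral sequence [G2, G3, GS]. Other known cases include finite groups, $O(2)$, $SO(3)$, and free or toral spectra (see [BK]), and the subgroups of $SU(3)$ and $Sp(2)$ [G5]. The general case is still stated as a conjecture in [G5] (April 2026).

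### New results

A *graded* abelian category is one equipped with an autoequivalence $\Sigma$.

**Theorem A.** For every compact Lie group $G$ of rank $r\ge1$ there are a graded Grothendieck category $\mathcal A_t(G)$ and a homology theory $\pi:\mathcal T\to\mathcal A_t(G)$ with the following properties.

1. There are exact, sum-preserving, jointly faithful functors $h_K:\mathcal A_t(G)\to\mathrm{Tors}_K$ and natural isomorphisms $h_K(\pi X)\cong h_K(X)$.
2. The injective dimension of $\mathcal A_t(G)$ is exactly $r+1$.
3. For all $X,Y\in\mathcal T$ there is a strongly convergent spectral sequence
$$E_2^{s,t}=\mathrm{Ext}^s_{\mathcal A_t(G)}(\Sigma^t\pi X,\pi Y)\Longrightarrow[X,Y]^G_{t-s}.$$
It is concentrated in $0\le s\le r+1$, so $E_{r+2}=E_\infty$. This is sharp for every $G$: there are pairs $X,Y$ with $E_\infty^{r+1,*}\ne0$, and pairs with $d_{r+1}\neq0$.
4. If $G$ is a torus, $(\mathcal A_t(G),\pi)$ is equivalent to the torsion model and homology theory of [G4]. In particular, Greenlees's category has injective dimension exactly $r+1$.

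A *differential object* of a graded abelian category $\mathcal A$ is an object $M$ with a map $d:M\to\Sigma M$ of square zero. Let $D_{dg}(\mathcal A)$ be the stable ∞-category obtained from the dg category of differential objects by inverting homology isomorphisms.

**Theorem B.** There is an equivalence of stable ∞-categories $\mathcal T\simeq D_{dg}(\mathcal A_t(G))$ under which $\pi$ corresponds to homology.

Thus rational $G$-spectra have an abelian algebraic model for every compact Lie group. The finer form of Greenlees's conjecture asks for a particular category of sheaves, of injective dimension $r$, generalizing the standard model. We do not construct that category, and we make no monoidal claim. For general $G$, our category is given by the construction in §4 and characterized by Proposition 7.1, rather than by explicit diagrams.

### Method

Complexifying the orbit category lets us put weights on $\mathcal T$, using a theorem of Cirici and Horel [CH]. The torsion model is the category of weighted objects whose Borel homologies are pure.

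Several ideas are borrowed. The principle that purity implies formality goes back to Deligne, Griffiths, Morgan and Sullivan, and we use the truncation argument in [CH, §2]. Passing to a graded version of a category is familiar from [BGS]. Our lower bound uses a $\lim^1$ term, as does [G4, §7.3]. The uniqueness argument in §7 follows the theory of adapted homology theories [PP].

## 2. Conventions and quoted results

### Equivariant homotopy theory

Fix complex representations $V_1,V_2,\dots$ of $G$ among which every irreducible occurs infinitely often. Put $\rho_n=V_1\oplus\dots\oplus V_n$, with $\rho_0=0$. Let
$$\mathcal P=\mathrm{Fun}(\mathrm{Orb}_G^{op},D(\mathbb Q)).$$
This is the derived category of modules over the singular chains on the orbit category. We use four standard facts.

**(E1)** The category $\mathcal T$ is the colimit, in presentable ∞-categories, of
$$\mathcal P\xrightarrow{S^{V_1}\wedge-}\mathcal P\xrightarrow{S^{V_2}\wedge-}\cdots .$$
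The $n$th structure functor is $Z\mapsto S^{-\rho_n}\wedge\Sigma^\infty Z$. This is Elmendorf's theorem together with [GM, Appendix C], tensored with $D(\mathbb Q)$.

**(E2)** The functor $\Phi^K$ preserves colimits, and there is a natural $W_K$-equivalence
$$\Phi^K(S^{-\rho_n}\wedge\Sigma^\infty Z)\simeq S^{-\rho_n^K}\wedge Z(G/K).$$
A spectrum $X$ is $K$-contractible if and only if $\phi_L(X)=0$ for all $L\subseteq K$. One may replace $\phi_L$ by $h_L$ here, because the Postnikov tower of $C_*(W_L^e)$ builds it from the trivial module in finitely many steps.

**(E3)** The $K$-space $\tilde E_K=\operatorname{colim}_nS^{\rho_n-\rho_n^K}$ has $K$-fixed points $S^0$, and contractible $L$-fixed points for $L\subsetneq K$. For $K$-spectra $X,Y$, geometric fixed points give an isomorphism [LMS, II.9]
$$[X,\tilde E_K\wedge Y]^K\cong[\Phi^KX,\Phi^KY].$$

**(E4)** There is the Wirthmüller equivalence $G_+\wedge_KY\simeq F_K(G_+,S^{\mathfrak g/\mathfrak k}\wedge Y)$ [LMS, II.6].

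### Weights

A *weighted complex* is a rational chain complex decomposed as a direct sum of subcomplexes indexed by integers, called weights. An element of degree $i$ and weight $j$ has *defect* $j-i$. The differential raises defect by one.

A weighted complex *has defects in* $I\subseteq\mathbb Z$ if its homology is concentrated in those defects. It is *pure* if it has defects in $\{0\}$. The shift $[1]$ raises degree by one, and $\langle1\rangle$ raises weight by one. The *pure shift* $\{1\}=[1]\langle1\rangle$ preserves defect.

**(H1)** There is a lax symmetric monoidal functor $C$ from complex varieties to weighted complexes with the following properties. After forgetting weights, it is joined to singular chains by a zigzag of monoidal natural quasi-isomorphisms. The weight $j$ part of $H_i(C(Y))$ is naturally dual to $\mathrm{Gr}^W_jH^i(Y)$.

This is due to Cirici and Horel [CH, §§4–7]. Their functor to complexes of mixed Hodge structures is composed with their monoidal splitting of the weight filtration over $\mathbb Q$. The resulting ∞-functor is made strict by [Hi, Theorem 4.1.1], as in [CH, Theorem 2.3]. One applies that theorem to the operad whose colours are pairs consisting of a variety and a weight.

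**(H2)** We need the following computations of Deligne [D]. The homology of a smooth projective variety is pure. The group $H_{2m-1}(\mathbb C^m\smallsetminus0)$ has weight $2m$. The homology of a connected linear algebraic group is an exterior algebra on odd-degree generators of defect $1$ [D, III, 9.1.5]. The number of generators is the rank of a maximal compact subgroup.

### Weighted modules

Let $\mathcal E$ be a small category enriched in weighted complexes. Write $\tilde D(\mathcal E)$ for the derived ∞-category of weighted modules, and $D(\mathcal E)$ for that of ordinary dg modules.

The forgetful functor $U:\tilde D(\mathcal E)\to D(\mathcal E)$ is conservative and preserves colimits. Its right adjoint $R$ puts a copy of a module in every weight. So $R$ preserves colimits, $(RX)\langle1\rangle\simeq RX$, and
$$RUY\simeq\bigoplus_jY\langle j\rangle. \tag{2.1}$$
In particular $Y$ is a natural retract of $RUY$. Hence $U$ is faithful on homotopy categories, and $X$ is compact whenever $UX$ is.

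Put $[X,Y]_{**}=\bigoplus_{i,j}[X[i]\langle j\rangle,Y]$. Its part of defect $s$ is $\bigoplus_j[X\{j\},Y[s]]$. By (2.1),
$$[X,Y]_{**}\cong[UX,UY]_*\qquad\text{for compact }X. \tag{2.2}$$

## 3. Weighted $G$-spectra

### Purity of Borel constructions

For a linear algebraic group $A$ and a weighted $C(A)$-module $Z$, put
$$Z_{hA}=C(\mathrm{pt})\otimes^L_{C(A)}Z.$$

**Lemma 3.1.**

(a) The complex $C(\mathrm{pt})_{hA}$ is pure.

(b) Suppose $A$ is connected. As a left or right $C(A)$-module, $C(\mathrm{pt})$ is a sequential colimit of modules $E_i$, each a finite iterated extension of modules $C(A)\{j\}$.

(c) If $A$ is connected and $Z$ has defects in $I$, then $Z_{hA}$ has defects in $I$.

*Proof.* (a) Suppose first that $A$ is connected. The spectral sequence
$$\mathrm{Tor}^{H_*A}(\mathbb Q,\mathbb Q)\Rightarrow H_*(C(\mathrm{pt})_{hA})$$
respects weights. An exterior generator of degree $2d-1$ and weight $2d$ contributes a divided power algebra on a class of total degree $2d$ and weight $2d$. So the target is pure and of finite type. For general $A$, use the weight-preserving surjection $H_*(BA^e)\to H_*(BA)$.

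(b) The homology of $C(A)$ lies in nonnegative degrees and $H_0=\mathbb Q$. Build a minimal cell resolution of $C(\mathrm{pt})$ by repeatedly killing a homogeneous basis of the lowest homology group of the cone. Its cells correspond to a homogeneous basis of $H_*(C(\mathrm{pt})_{hA})$. By (a), its skeleta $E_i$ have the required form.

(c) We have $Z_{hA}=\operatorname{colim}E_i\otimes^L_{C(A)}Z$. Each term is a finite iterated extension of pure shifts of $Z$. ∎

Let $G_{\mathbb C}$ be the complexification of $G$, and put
$$O(K,H)=(G_{\mathbb C}/H_{\mathbb C})^{K}=\mathrm{Map}_{G_{\mathbb C}}(G_{\mathbb C}/K_{\mathbb C},G_{\mathbb C}/H_{\mathbb C}).$$
These are smooth varieties, and composition is algebraic.

Mostow's decomposition [Mo] is a $G$-diffeomorphism $G_{\mathbb C}/H_{\mathbb C}\cong G\times_Hi\mathfrak h^\perp$. Hence the inclusions $(G/H)^K\to O(K,H)$, which respect composition, are homotopy equivalences. In particular $W_K$ includes by a homotopy equivalence into the linear algebraic group $O(K,K)=N_{G_{\mathbb C}}(K_{\mathbb C})/K_{\mathbb C}$. Let $\Gamma_K$ be the identity component of this group.

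**Lemma 3.2.** The complex $C(O(K,H))_{h\Gamma_K}$ is pure.

*Proof.* At a point $x\in O(K,H)$, the surjection $\mathfrak g_{\mathbb C}\to T_x(G_{\mathbb C}/H_{\mathbb C})$ is $K$-equivariant. It therefore induces a surjection $\mathfrak g_{\mathbb C}^K\to T_xO(K,H)$. So the identity component of the centralizer of $K$ has open orbits on $O(K,H)$, and hence so does $\Gamma_K$.

Thus $O(K,H)$ is a finite disjoint union of orbits $\Gamma_K/A$. The natural map $C(\mathrm{pt})_{hA}\to C(\Gamma_K/A)_{h\Gamma_K}$ is a quasi-isomorphism, because this is true for singular chains. Now apply Lemma 3.1(a). ∎

### The weighted category

Let $\mathcal O$ be the weighted dg category with $\mathcal O(K,H)=C(O(K,H))$. Put $\tilde{\mathcal P}=\tilde D(\mathcal O)$, using right modules, and let $P_H=\mathcal O(-,H)$.

For a complex representation $V$, the variety $O(K,H)\times(V^K\smallsetminus0)$ is the space of $G_{\mathbb C}$-maps
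$$G_{\mathbb C}/K_{\mathbb C}\to G_{\mathbb C}/H_{\mathbb C}\times(V\smallsetminus0).$$
Composition on either side therefore makes
$$B_V(K,H)=\mathrm{cone}\Big(C\big(O(K,H)\times(V^K\smallsetminus0)\big)\to C(O(K,H))\Big)$$
a weighted $\mathcal O$-bimodule. Replace it cofibrantly, and put $\Theta_V=-\otimes_{\mathcal O}B_V$.

Forget weights for a moment. By (H1) and Mostow's decomposition, $\mathcal O$ is quasi-equivalent to the chains on $\mathrm{Orb}_G$. Under this equivalence, $B_V$ corresponds to the bimodule $\tilde C_*((S^V\wedge G/H_+)^K)$. So $D(\mathcal O)\simeq\mathcal P$, and $\Theta_V$ lifts $S^V\wedge-$. In particular $\Theta_V$ preserves compact objects. Define
$$\tilde{\mathcal T}=\operatorname{colim}\big(\tilde{\mathcal P}\xrightarrow{\Theta_{V_1}}\tilde{\mathcal P}\xrightarrow{\Theta_{V_2}}\cdots\big)$$
in presentable ∞-categories.

This is again a category of weighted modules. Indeed, let $\mathcal E_n$ have as objects the compact cofibrant modules $\Theta_{V_n}\cdots\Theta_{V_{i+1}}P_H$, for $0\le i\le n$. Its morphisms are finite sums of homogeneous maps. Then $\tilde D(\mathcal E_n)\simeq\tilde{\mathcal P}$, and $D(\mathcal E_n)\simeq\mathcal P$ by (2.2). Let $\mathcal E$ be the colimit of the $\mathcal E_n$ along the functors $\Theta_{V_{n+1}}$. Passing to derived categories takes filtered colimits to colimits of presentable ∞-categories. So (E1) gives
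$$\tilde{\mathcal T}\simeq\tilde D(\mathcal E),\qquad\mathcal T\simeq D(\mathcal E).$$
Everything said in §2 now applies to $U:\tilde{\mathcal T}\rightleftarrows\mathcal T:R$.

Let $\sigma_n:\tilde{\mathcal P}\to\tilde{\mathcal T}$ be the structure functors, with right adjoints $\omega_n$. As for any such sequential colimit,
$$X\simeq\operatorname{colim}_n\sigma_n\omega_nX. \tag{3.1}$$
The objects $P_{n,H}=\sigma_nP_H$ and their shifts are compact generators, and $UP_{n,H}=S^{-\rho_n}\wedge G/H_+$.

### Weights on geometric fixed points

**Lemma 3.3.** Let $A$ be $1$ or $\Gamma_K$, let $F(Z)=Z(K)_{hA}$, and let $m=\dim_{\mathbb C}V^K$. Every equivalence $F[2m]\simeq F\Theta_V$ of unweighted functors on $\mathcal P$ lifts, up to homotopy, to a weighted equivalence $F\{2m\}\simeq F\Theta_V$.

*Proof.* Both functors are given by tensoring with left $\mathcal O$-modules. The module for $F$ is
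$$C(\mathrm{pt})\otimes^L_{C(A)}\mathcal O(K,-),$$
which is induced from the trivial $C(A)$-module. Put $N=F\Theta_V(P_K)$. Natural transformations $F[2m]\to F\Theta_V$ therefore correspond to $C(A)$-maps $C(\mathrm{pt})[2m]\to N$. The same holds with weights.

Homotopy classes of such maps correspond to elements of $H_{2m}(N)$. For $A=1$ this is immediate. For $A=\Gamma_K$, the homology of $N$ is the reduced homology of $(W_{K+}\wedge S^{V^K})_{hW_K^e}$, which is concentrated in degree $2m$. So source and target have homology in the same single degree. The assertion follows because $C(A)$ is connective with $H_0=\mathbb Q$. In the same way, weighted maps $C(\mathrm{pt})\{2m\}\to N$ correspond to the elements of weight $2m$.

In both cases $H_{2m}(N)=H_0(W_K)\otimes\tilde H_{2m}(S^{V^K})$, and all of this has weight $2m$ by (H2). So every transformation lifts. A lift of an equivalence is an equivalence because $U$ is conservative. ∎

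Put $d_n=\dim_{\mathbb C}\rho_n^K$. Consider either of the functors $\Phi^K$ and $(\Phi^K-)_{hW^e_K}$ from $\mathcal T$ to $D(\mathbb Q)$. By (E2) and the Thom isomorphism, its restriction to the $n$th copy of $\mathcal P$ is $F[-2d_n]$, for the corresponding $F$.

A colimit-preserving functor out of the sequential colimit is specified by its restrictions together with equivalences linking consecutive ones. Lemma 3.3 lifts these equivalences. So both functors lift to colimit-preserving functors from $\tilde{\mathcal T}$ to weighted complexes, commuting with shifts.

For $X\in\tilde{\mathcal T}$, write $\phi_K(X)$ and $h_K(X)$ for $\phi_K(UX)$ and $h_K(UX)$ with these weights. Write $\phi_K^d$ and $h_K^d$ for the parts of defect $d$. By construction,
$$\phi_K(\sigma_nZ)=H_*(Z(K))\{-2d_n\},\qquad h_K(\sigma_nZ)=H_*(Z(K)_{h\Gamma_K})\{-2d_n\}. \tag{3.2}$$

**Proposition 3.4.**

(a) Every $h_K(P_{n,H})$ is pure.

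(b) Fix $K$. If $[P_{n,K},X]_{**}$ has defects in $I$ for all $n$, then so do $\phi_K(X)$ and $h_K(X)$.

*Proof.* Part (a) follows from (3.2) and Lemma 3.2. For (b), note that $[P_{n,K},X]_{**}$ is the homology of $(\omega_nX)(K)$. Now apply (3.1), (3.2) and Lemma 3.1(c). ∎

## 4. The torsion model

Let $\tilde{\mathcal T}^{\le0}$ be generated under colimits and extensions by the objects $P_{n,H}\{j\}$. This defines an accessible t-structure [Lu, 1.4.4.11], which we index cohomologically. An object $X$ lies in $\tilde{\mathcal T}^{\ge0}$ exactly when every $[P_{n,H},X]_{**}$ has defects $\geq0$.

The generators are compact, so $\tilde{\mathcal T}^{\geq0}$ is closed under filtered colimits. Hence the heart is a Grothendieck category [Lu, 1.3.5.23], and it is closed under filtered colimits in $\tilde{\mathcal T}$.

**Definition.** Let $\mathcal A=\mathcal A_t(G)$ be this heart, graded by $\Sigma=\{1\}$. Let $\mathcal H^0:\tilde{\mathcal T}\to\mathcal A$ be the cohomology functor, and put $\pi X=\mathcal H^0(RX)$.

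The functor $\pi$ is homological and preserves sums. It commutes with $\Sigma$ because $(RX)\langle1\rangle\simeq RX$. Since $M\langle j\rangle=M\{j\}[-j]$, formula (2.1) gives a natural isomorphism
$$\pi(UM)\cong M\qquad(M\in\mathcal A). \tag{4.1}$$

**Proposition 4.1.** An object $X\in\tilde{\mathcal T}$ lies in $\mathcal A$ if and only if every $h_K(X)$ is pure. In that case every $\phi_K(X)$ has defects $\geq0$. For all $X$ we have $h_K(\mathcal H^0X)=h_K^0(X)$.

*Proof.* By Proposition 3.4(a), $h_K$ takes $\tilde{\mathcal T}^{\le0}$ to defects $\le0$. By Proposition 3.4(b), both $h_K$ and $\phi_K$ take $\tilde{\mathcal T}^{\ge0}$ to defects $\ge0$. Thus $h_K$ commutes with truncations.

If every $h_K(X)$ is pure, then $\tau^{<0}X$ and $\tau^{>0}X$ are killed by every $h_K$. They vanish by (E2). ∎

In particular $P_{n,H}\in\mathcal A$.

**Proposition 4.2.** Let $J\in\mathcal A$ be injective.

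(a) The map $\mathcal H^0:[X,J]\to\mathrm{Hom}_{\mathcal A}(\mathcal H^0X,J)$ is bijective for all $X\in\tilde{\mathcal T}$.

(b) The map $\pi:[X,UJ]^G\to\mathrm{Hom}_{\mathcal A}(\pi X,J)$ is bijective for all $X\in\mathcal T$.

Moreover, $\mathrm{Ext}^s_{\mathcal A}(M,N)\cong[M,N[s]]$ for all $M,N\in\mathcal A$.

*Proof.* (a) By Brown representability, the functor $\mathrm{Hom}_{\mathcal A}(\mathcal H^0(-),J)$ is represented by an object $\hat J$. Since $P_{n,K}\{j\}\in\mathcal A$, every $[P_{n,K},\hat J]_{**}$ is pure. Propositions 3.4(b) and 4.1 give $\hat J\in\mathcal A$. The universal map $\hat J=\mathcal H^0\hat J\to J$ is then an isomorphism, by the Yoneda lemma in $\mathcal A$.

(b) Both sides are cohomological in $X$ and take sums to products. So it suffices to treat $X=UP$ with $P=P_{n,H}\{j\}$. By (2.2) and (a),
$$[UP,UJ]^G=\bigoplus_i[P\{i\}[-i],J]=\mathrm{Hom}_{\mathcal A}(P,J).$$
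This identification is induced by $U$, and $\pi$ is its inverse by (4.1).

Finally, (a) gives $[M,J[s]]=0$ for $M\in\mathcal A$ and $s\ne0$. The formula for Ext follows by dimension shifting. ∎

**Proof of Theorem A(1).** For $M\in\mathcal A$, regard $h_K(M)=h_K(UM)$ as an object of $\mathrm{Tors}_K$. This functor preserves sums. It is exact because connecting homomorphisms change defect. The functors $h_K$ jointly detect zero objects, so they are jointly faithful.

The counit gives a natural linear map
$$\epsilon_X:\ h_K(\pi X)=h^0_K(RX)\subseteq h_K(URX)\longrightarrow h_K(X).$$
For $X=UM$ with $M\in\mathcal A$, it is the identity under (4.1). Such objects $X$ include all suspensions of a set of compact generators. Both sides are homological and preserve sums, so $\epsilon_X$ is always bijective.

By Proposition 4.2(b), a monomorphism from $\pi X$ to an injective $J$ is realized by a map $X\to UJ$. This exhibits $\epsilon_X$ as a restriction of the module map $\epsilon_{UJ}$. So $\epsilon_X$ is a module isomorphism. ∎

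## 5. The injective dimension

### Simple objects

Fix $K$, and put $w_K=\operatorname{rank}W_K\le r$. The class of $\{1\}\times S^{V_n^K}$ has degree and weight $2\dim V_n^K$. It therefore defines a map
$$P_K\to\Theta_{V_n}P_K\{-2\dim V_n^K\}.$$
These maps give a sequence $Q_0\to Q_1\to\cdots$, where
$$Q_n=\sigma_0\Theta_{V_1}\cdots\Theta_{V_n}P_K\{-2d_n\},\qquad UQ_n=G_+\wedge_KS^{\rho_n-\rho_n^K}.$$
The underlying maps are induced by the inclusions of spheres. Each $Q_n$ is compact, and it lies in $\mathcal A$ by Lemmas 3.2 and 3.3. Put
$$\Delta_K=\operatorname{colim}_nQ_n\in\mathcal A,\qquad U\Delta_K=G_+\wedge_K\tilde E_K.$$

We have $h_L(\Delta_K)=0$ unless $L$ is conjugate to $K$. The map $Q_0\to\Delta_K$ is an equivalence on $\Phi^K$. Hence
$$h_K(\Delta_K)=\mathbb Q[\pi_0W_K],\qquad\phi_K(\Delta_K)=H_*(O(K,K)).$$
By (H2), the part of $\phi_K(\Delta_K)$ in the top degree $\dim W_K$ has defect $w_K$.

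**Lemma 5.1.** A nonzero map $f:X\to\Delta_K\{j\}[s]$ in $\tilde{\mathcal T}$ is nonzero on $\phi_K^{w_K-s}(X)$.

*Proof.* We have $\dim(\mathfrak g/\mathfrak k)^K=\dim W_K$. So (E3) and (E4) give a natural isomorphism
$$[Y,U\Delta_K]^G\cong\mathrm{Hom}_{\mathbb Q}\big(\phi_K(Y)_{\dim W_K},\mathbb Q\big)\qquad(Y\in\mathcal T). \tag{5.1}$$
By naturality, a nonzero map to $U\Delta_K$ has nonzero image in the top degree of $\phi_K(\Delta_K)$. Apply this to a desuspension of $Uf$, which is nonzero because $U$ is faithful. The top-degree part of $\phi_K(\Delta_K\{j\}[s])$ has defect $w_K-s$. ∎

**Lemma 5.2.** Each $\Delta_K$ is a finite direct sum of simple objects. Every nonzero object of $\mathcal A$ contains a simple summand of some $\Delta_K\{j\}$.

*Proof.* Suppose $M\in\mathcal A$ satisfies $h_L(M)=0$ for all $L\subsetneq K$. By (E2), $UM\simeq\tilde E_K\wedge UM$ as a $K$-spectrum. For any virtual complex representation $V$ of $K$, (E3) then gives
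$$[G_+\wedge_KS^V,UM]^G_*\cong[S^{V^K},\Phi^KUM]_*.$$
This isomorphism is evaluation on the class of $\{1\}\times S^{V^K}$ in $\phi_K(G_+\wedge_KS^V)$. For the objects $Q_n$ and $P_{n,K}$, that class has defect zero. By (2.2) we obtain weight-preserving isomorphisms
$$[Q_n,M]_{**}\cong\phi_K(M),\qquad[P_{n,K},M]_{**}\cong\phi_K(M)\{2d_n\}. \tag{5.2}$$
The first family is compatible with the maps $Q_n\to Q_{n+1}$. The Milnor sequence therefore gives
$$\mathrm{Hom}_{\mathcal A}(\Delta_K\{j\},M)\cong\phi^0_K(M)_j. \tag{5.3}$$

Take $M=\Delta_K$ and $j=0$. Then (5.3) says that $h_K$ identifies $\mathrm{End}(\Delta_K)$ with the endomorphism ring of the regular representation of $\pi_0W_K$. Primitive idempotents split $\Delta_K$ into summands whose only nonzero component, up to conjugacy, is an irreducible representation. These summands are simple by Theorem A(1).

Now let $M$ be any nonzero object. Closed subgroups satisfy the descending chain condition, so we can choose $K$ minimal with $h_K(M)\neq0$. Suppose $\phi_K^0(M)=0$. Then $\phi_K(M)$ has defects $\geq1$. By (5.2) and Proposition 3.4(b), so does $h_K(M)$. This is impossible, since $h_K(M)$ is pure and nonzero.

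So (5.3) gives a nonzero map $\Delta_K\{j\}\to M$. It is injective on some simple summand. ∎

### The upper bound

**Proposition 5.3.** The injective dimension of $\mathcal A$ is at most $r+1$.

*Proof.* Let $P\in\mathcal A$ be compact in $\tilde{\mathcal T}$. By Proposition 4.1, $\phi_K(P)$ has defects $\geq0$. So Lemma 5.1 gives $[P,\Delta_K\{j\}[s]]=0$ for $s>r$.

By Lemma 5.2, every $N\in\mathcal A$ has a continuous transfinite filtration whose successive quotients are summands of objects $\Delta_K\{j\}$. Induct along this filtration, using compactness of $P$ at limit ordinals. This gives
$$[P,N[s]]=0\qquad(s>r).$$
Apply this to the objects $Q_n$ in the Milnor sequence
$$0\to{\lim}^1_n[Q_n,N[s-1]]\to\mathrm{Ext}^s_{\mathcal A}(\Delta_K,N)\to\lim_n[Q_n,N[s]]\to0. \tag{5.4}$$
We get $\mathrm{Ext}^{r+2}(S,N)=0$ for every simple $S$ and every $N$.

Let $N'$ be the $(r+1)$st cosyzygy in an injective resolution of $N$. Then $\mathrm{Ext}^1(S,N')=0$ for all simple $S$. Let $E$ be the injective hull of $N'$. If $E/N'$ were nonzero, it would contain a simple object. That object would lift to a subobject of $E$ meeting $N'$ trivially, contradicting essentiality. So $N'$ is injective. ∎

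### The lower bound

**Proposition 5.4.** If $T$ is a maximal torus of $G$, then $\mathrm{Ext}^{r+1}_{\mathcal A}(\Delta_T,N)\neq0$ for some $N$.

*Proof.* Let $Q_n$ be the sequence for $K=T$. For the trivial subgroup we have $\Delta_1=P_{0,1}$ and $w_1=r$. Take the modules $E_i$ of Lemma 3.1(b) for $A=\Gamma_1=G^e_{\mathbb C}$, and put
$$N_i=\sigma_0\big(P_1\otimes^L_{C(A)}E_i\big),\qquad N_\infty=\operatorname{colim}_iN_i.$$
Each $N_i$ is a finite iterated extension of pure shifts of $\Delta_1$, so it lies in $\mathcal A$. Also $UN_\infty=(G\times_{G^e}EG^e)_+$. As a $T$-spectrum this is a finite wedge of copies of $ET_+$.

*Step 1: for fixed $i$, the tower $[Q_n,N_i]_{**}$ is pro-zero and has finite-dimensional terms.* Both properties are preserved by extensions, so it suffices to treat $\Delta_1$. By (2.2) and (5.1), the tower $[Q_n,\Delta_1]_{**}$ is dual, up to shift, to the sequence
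$$\tilde H_*(G_+\wedge_TS^{\rho_n-\rho_n^T}).$$
These spaces are finite-dimensional. Their lowest nonzero degrees tend to infinity, because $T\ne1$. This proves the claim.

*Step 2: the maps $[Q_n,N_\infty]_{**}\to[Q_0,N_\infty]_{**}$ are surjective, with nonzero target.* Up to shifts, each map is a finite sum of copies of multiplication by the Euler class of $\rho_n-\rho_n^T$ on $H_*(BT)$. This class is a nonzero element of the polynomial ring $H^*(BT)$. It acts injectively on $H^*(BT)$, and hence surjectively on $H_*(BT)$.

*Step 3: $[Q_0,N_\infty]_{**}$ is concentrated in defect $r$.* Let $B\supseteq T_{\mathbb C}$ be a Borel subgroup of $G^e_{\mathbb C}$. Then $G_{\mathbb C}/T_{\mathbb C}$ is an affine space bundle over the smooth projective variety $G_{\mathbb C}/B$. So $\phi_1(Q_0)=H_*(G_{\mathbb C}/T_{\mathbb C})$ is pure. By Lemma 5.1, $[Q_0,\Delta_1]_{**}$ is concentrated in defect $r$. The claim follows by extensions and compactness.

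*Step 4: conclusion.* By Steps 2 and 3, after applying one pure shift to all the $N_i$, we may assume $[Q_0,N_\infty[r]]\neq0$. By Step 2 and compactness, for each $n$ there is an $i$ such that
$$[Q_n,N_i[r]]\to[Q_0,N_i[r]]$$
is nonzero. Put $N=\bigoplus_{i<\infty}N_i$ and
$$A_n=[Q_n,N[r]]=\bigoplus_i[Q_n,N_i[r]].$$
The images of the maps $A_n\to A_0$ are all nonzero. By Step 1 their intersection is zero. So the tower $(A_n)$ is not Mittag-Leffler.

A tower of countable abelian groups with $\lim^1=0$ is Mittag-Leffler [Gr]. The groups $A_n$ are countable by Step 1, so $\lim^1A_n\ne0$. Now apply (5.4) with $s=r+1$. ∎

Propositions 5.3 and 5.4 prove Theorem A(2).

## 6. The spectral sequence and the algebraic model

### Construction of the spectral sequence

Given $Y\in\mathcal T$, choose an injective resolution
$$0\to\pi Y\to J^0\to\dots\to J^{r+1}\to0.$$
Put $Y_0=Y$. Inductively, Proposition 4.2(b) realizes the monomorphism $\pi Y_s\to\Sigma^{-s}J^s$ by a map $Y_s\to\Sigma^{-s}UJ^s$. Let $Y_{s+1}$ be its fibre. Then $\Sigma^{s+1}\pi Y_{s+1}$ is the next cosyzygy of the resolution.

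In particular $\pi Y_{r+2}=0$. So $Y_{r+2}\simeq0$, by Theorem A(1) and (E2).

Apply $[X,-]^G_*$ to this finite tower. By Proposition 4.2(b), the $E_1$-term is $\mathrm{Hom}_{\mathcal A}(\Sigma^t\pi X,J^s)$, with $d_1$ induced by the resolution. This gives the spectral sequence of Theorem A(3), with its vanishing line and strong convergence. We prove sharpness after Theorem B.

### Proof of Theorem B

Let $\mathcal J$ be the dg category whose objects are the injectives of $\mathcal A$. Its morphisms of degree $i$ are $\mathrm{Hom}_{\mathcal A}(\Sigma^iJ,J')$, and its differential is zero. We regard it as small in a larger universe. We show that both sides of Theorem B are the pretriangulated hull of $\mathcal J$, that is, its closure under shifts and finitely many cones.

*The algebraic side.* Regard an injective $J$ as a differential object with $d=0$. For any differential object $M$, injectivity gives
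$$H_i\,\mathrm{Hom}(M,J)=\mathrm{Hom}_{\mathcal A}(\Sigma^iH(M),J). \tag{6.1}$$
So $\mathrm{Hom}(-,J)$ inverts homology isomorphisms, and it computes derived mapping complexes. Hence $\mathcal J$ embeds fully faithfully in $D_{dg}(\mathcal A)$.

By (6.1), the tower construction above also works in $D_{dg}(\mathcal A)$. It builds every object from objects of $\mathcal J$ in finitely many steps. So $D_{dg}(\mathcal A)$ is the pretriangulated hull of $\mathcal J$.

*The topological side.* The towers show that $\mathcal T=D(\mathcal E)$ is the pretriangulated hull of its full dg subcategory on the objects $UJ$. It remains to identify this subcategory with $\mathcal J$.

Represent each injective $J$ by a cofibrant weighted $\mathcal E$-module. Then $UJ$ is also cofibrant. Let
$$\mathcal D(J,J')\subseteq\mathrm{Hom}_{\mathcal E}(UJ,UJ')$$
be the subcomplex of finite sums of weight-homogeneous maps. These complexes form a weighted dg category $\mathcal D$, with homology $[J,J']_{**}$. By Proposition 4.2(a), this homology is pure and equals $\mathcal J(J,J')$. By Proposition 4.2(b), the displayed inclusion is a quasi-isomorphism.

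Let $\tau\mathcal D\subseteq\mathcal D$ be spanned by the morphisms of negative defect and the cycles of defect zero. Defect is additive under composition, and the differential raises it by one. So $\tau\mathcal D$ is a dg subcategory, and projection onto homology in defect zero is a dg functor. By purity, both functors
$$\mathcal D\longleftarrow\tau\mathcal D\longrightarrow\mathcal J$$
are quasi-equivalences. This gives an equivalence $\mathcal T\simeq D_{dg}(\mathcal A)$ taking $UJ$ to $J$.

*Compatibility with homology.* If $X$ corresponds to $M$, then Proposition 4.2(b) and (6.1) give
$$\mathrm{Hom}_{\mathcal A}(\pi X,J)\cong\mathrm{Hom}_{\mathcal A}(H(M),J),$$
naturally in $X$ and in the injective $J$. Since there are enough injectives, $\pi X\cong H(M)$ naturally. ∎

### Sharpness in Theorem A(3)

By Theorem B we may work with differential objects. Choose $0\ne\xi\in\mathrm{Ext}^{r+1}(M,N)$. Choose injective resolutions $M\to I^\bullet$ and $N\to J^\bullet$ of length at most $r+1$. Let $X$ be $M$ with zero differential.

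First take $Y=\mathrm{Tot}\,J^\bullet=\bigoplus_s\Sigma^{-s}J^s$. The filtration by $s$ is an Adams tower. The spectral sequence has no differential after $d_1$, so $\xi$ gives a nonzero element of $E_\infty^{r+1,*}$.

Next, extend a cocycle $M\to J^{r+1}$ representing $\xi$ to a map $g:I^0\to J^{r+1}$. Since $I^{-1}=0=J^{r+2}$, this defines a chain map
$$\mathrm{Tot}\,I^\bullet\to\Sigma^{r+1}\mathrm{Tot}\,J^\bullet.$$
Let $Y$ be its cone, and let $F^sY$ be the sum of the terms of resolution degree at least $s$.

The differential of $Y$ is the sum of the resolution differentials, which raise filtration by $1$, and $g$, which raises it by $r+1\geq2$. Exactness of the resolutions shows that $H(F^sY)\to F^sY/F^{s+1}Y$ is a monomorphism. So this filtration is an Adams tower.

In the spectral sequence of the filtered complex $\mathrm{Hom}(M,Y)$, we therefore have $d_k=0$ for $2\le k\le r$. The differential $d_{r+1}$ sends the class of $M\to I^0$ to $\pm\xi\neq0$. ∎

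## 7. Uniqueness, and comparison with Greenlees's category

The next proposition shows in particular that $\mathcal A_t(G)$ does not depend on the choices made in §3.

**Proposition 7.1.** Let $\mathcal B$ be a graded abelian category with enough injectives. Let $\pi':\mathcal T\to\mathcal B$ be a homology theory satisfying the following conditions.

(i) We have $\pi'(f)=0$ if and only if $h_K(f)=0$ for all $K$.

(ii) Every injective is isomorphic to $\pi'Y$ for some $Y$ such that $\pi':[X,Y]^G\to\mathrm{Hom}(\pi'X,\pi'Y)$ is bijective for all $X$.

Then there is an equivalence $\mathcal B\simeq\mathcal A_t(G)$ carrying $\pi'$ to $\pi$.

*Proof.* Call a map *$h$-null* if every $h_K$ kills it. Let $\mathcal I$ be the full subcategory of the homotopy category of $\mathcal T$ on the objects that receive no nonzero $h$-null map. The objects in (ii) lie in $\mathcal I$.

Conversely, let $Y\in\mathcal I$. Embed $\pi'Y$ in an injective, and realize the embedding by a map $Y\to Y'$ with $Y'$ as in (ii). The map from the fibre to $Y$ is $h$-null, hence zero. So $Y$ is a retract of $Y'$. It follows that $\pi'$ restricts to an equivalence from $\mathcal I$ to the category of injectives of $\mathcal B$.

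The same applies to $\pi$, by Theorem A(1) and Proposition 4.2(b). The resulting equivalence between the categories of injectives commutes with $\Sigma$. It extends to the abelian categories by taking kernels. It matches $\pi'X$ with $\pi X$, because both induce the functor $[X,-]^G$ on $\mathcal I$. ∎

**Proof of Theorem A(4).** Let $G$ be a torus, and let $(\mathcal B,\pi')$ be the torsion model and homology theory of [G4]. Morphisms in $\mathcal B$ are determined by their components. The $K$-component of $\pi'X$ is a fixed suspension of $h_K(X)$. This gives (i).

We use two results from [G4].

- The category $\mathcal B$ has enough injectives [G4, Lemma 6.2].
- For each $K$ there is an inverse system of finite spectra $F_i$ such that $\operatorname{colim}_i\mathrm{Hom}(\pi'F_i,M)_*$ is naturally the $K$-component of $M$, up to a fixed suspension. For $M=\pi'Y$, the map to this colimit from $\operatorname{colim}_i[F_i,Y]^G_*$ is bijective [G4, Proposition 8.4 and the discussion preceding it].

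Condition (ii) now follows as in [G4, Lemma 9.2]. For an injective $I$, let $Y$ represent $\mathrm{Hom}(\pi'(-),I)$, with universal map $u:\pi'Y\to I$. In the sequence
$$\operatorname{colim}_i[F_i,Y]^G_*\to\operatorname{colim}_i\mathrm{Hom}(\pi'F_i,\pi'Y)_*\xrightarrow{u_*}\operatorname{colim}_i\mathrm{Hom}(\pi'F_i,I)_*,$$
the first map and the composite are bijective. So $u$ is an isomorphism on every component. This gives (ii), and Proposition 7.1 applies. ∎
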